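# Self-focusing of high-frequency waves down to the wavelength scale in nonlinear dispersive media

Claude

*Autonomous unpublished manuscript*

**Abstract.** Light pulses with wavelength of order $\varepsilon$ in a Kerr medium are governed by semilinear Friedrichs systems such as the Maxwell–Lorentz system. Envelope approximations of such pulses have been justified on time intervals on which the amplitude remains of order one. In two and three dimensions, however, the limiting nonlinear Schrödinger equation predicts a collapse. We prove that the exact solution follows this collapse until its width is comparable to the wavelength. In two dimensions, for an open set of $\varepsilon$-independent envelopes just above the critical power, the amplitude grows from order one to order $\varepsilon^{-1}$, up to a power of $|\log\varepsilon|$. In three dimensions, after adjusting finitely many parameters in the data, the amplitude reaches $c/\varepsilon$. There the Schrödinger approximation has relative error $O((\varepsilon/\lambda)^\gamma)$, for any fixed $\gamma<1$, when the pulse has width $\lambda$. No Hamiltonian structure of the system is needed. The proofs use an envelope which is corrected by the exact solution, in such a way that the remainder evolves almost isometrically in the Wiener algebra.

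## 1 Introduction

We study wave packets in dimension $d\in\{2,3\}$ which solve

$$
\partial_tu+A(\partial)u+\frac1\varepsilon Eu=\varepsilon T(u,u,u),\qquad u(0,x)=p(x)e^{i\kappa\cdot x/\varepsilon}+c.c.\tag{1.1}
$$

Here $u(t,x)\in\mathbb R^n$, $\kappa\ne0$, and $A(\partial)=\sum_\mu A_\mu\partial_\mu$ with real symmetric matrices $A_\mu$. The matrix $E$ is real and skew-symmetric, and $T$ is trilinear. Our main example is the Maxwell–Lorentz system

$$
\begin{aligned}
\partial_t\mathsf B+\operatorname{curl}\mathsf E&=0,&\partial_t\mathsf Q-\tfrac1\varepsilon(\mathsf E-\mathsf P)&=\varepsilon|\mathsf P|^2\mathsf P,\\
\partial_t\mathsf E-\operatorname{curl}\mathsf B+\tfrac1\varepsilon\mathsf Q&=0,&\partial_t\mathsf P-\tfrac1\varepsilon\mathsf Q&=0.
\end{aligned}\tag{1.2}
$$

Let $\nu$ be a suitable eigenvector of $A(\kappa)-iE$, with eigenvalue $\omega$ and group velocity $c_g$. For $p=a_0\nu+O(\varepsilon)$, the classical approximation is

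$$
u(t,x)\approx a(\varepsilon t,x-c_gt)\,\nu\,e^{i(\kappa\cdot x-\omega t)/\varepsilon}+c.c.\tag{1.3}
$$

In the focusing case, and after a normalization, $a$ solves the nonlinear Schrödinger equation

$$
i\partial_\tau a+\Delta a+|a|^2a=0,\qquad a(0)=a_0.\tag{1.4}
$$

The error of (1.3) is $O(\varepsilon)$ on intervals $[0,t_{\rm end}/\varepsilon]$; see Colin and Lannes [8]. Baumstark and Jahnke [2, 3] obtained $O(\varepsilon^2)$ for the slowly varying envelope approximation and $O(\varepsilon^3)$ after including the third harmonic. Further refinements, including approximations of arbitrary order, are found in [4, 15, 19].

All these results concern intervals on which $u$ is bounded uniformly in $\varepsilon$. They therefore stop short of self-focusing: solutions of (1.4) may shrink to zero width and blow up at a finite time $\tau_*$. This need not correspond to a singularity of Maxwell's equations, since Joly, Métivier and Rauch [16] proved global regularity for saturated versions of (1.2). The question is how much of the predicted collapse really takes place.

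Scaling sets a natural limit. The function $\varepsilon u(\varepsilon t,\varepsilon x)$ solves (1.1) with $\varepsilon=1$. A pulse of width $\varepsilon$ and amplitude $1/\varepsilon$ is thus neither slowly modulated nor weakly nonlinear. Gronwall's lemma does not get near this limit. By the time the width is $\lambda$, it has amplified errors by at least $\exp(C\int\|a\|_\infty^2\,d\tau)$. For the collapses considered here, this factor is an uncontrolled power of $1/\lambda$ if $d=3$, and it exceeds every such power if $d=2$.

In this work we show that the limit is reached. For $d=2$, let $a_0\in H^6$ be any envelope with negative energy and with power slightly above the critical value. Theorem 4.4 gives times $\tau_\varepsilon\to\tau_*$ with

$$
\|u(\tau_\varepsilon/\varepsilon)\|_\infty\ge\frac{c}{\varepsilon\,|\log\varepsilon|^{K}},\tag{1.5}
$$

where $K$ is an absolute constant. At that time the envelope is close to the ground state of (1.4), compressed to a width of order $\varepsilon|\log\varepsilon|^K$. Below the critical power the amplitude remains bounded on every interval $[0,t_{\rm end}/\varepsilon]$.

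For $d=3$ there is no logarithmic loss. Theorem 5.4 provides smooth, compactly supported data and a Schrödinger approximation $\widetilde u$ such that

$$
\|u(t)\|_\infty\ge\frac c\lambda,\qquad\|u(t)-\widetilde u(t)\|_\infty\le\frac C\lambda\Big(\frac\varepsilon\lambda\Big)^\gamma,\qquad\lambda=\sqrt{1-\varepsilon t},\tag{1.6}
$$

until $\lambda$ is a fixed multiple of $\varepsilon$. Any $\gamma<1$ is allowed. Every envelope near a self-similar profile yields such data after a correction from a fixed finite-dimensional space. In particular, for (1.2) with $\varepsilon=1$, pulses of arbitrarily small amplitude grow to a fixed amplitude. To our knowledge, these are the first proofs of collapse to the wavelength scale for (1.1) or (1.2).

Self-focusing in Maxwell's equations has been studied numerically, for instance in [27], and through modified Schrödinger equations; see [13] and the open problems in [11]. Our analysis uses two results on (1.4). The first is the log-log theory of Merle and Raphaël [20–22, 24]. For $d=2$ it rests on a spectral property whose proof is numerically assisted [12]. The second is the computer-assisted construction of a self-similar solution for $d=3$ by Donninger and Schörkhuber [10]. Its finite-codimensional stability within (1.4) follows from work of Li [18]. Log-log collapse is known to survive certain perturbations which become negligible as the solution concentrates [9]. Here, by contrast, the perturbation has the growing relative size $\varepsilon/\lambda$, and it couples the envelope to all other modes of the system.

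Section 2 introduces the assumptions and the corrected envelope. Section 3 contains the central estimate for the remainder. We prove (1.5) in Section 4 and (1.6) in Section 5.

**Notation.** We take $T$ symmetric, extend it trilinearly to $\mathbb C^n$, and write $T(u)=T(u,u,u)$. We set $D=-i\nabla$ and denote the $L^q$ norm by $\|\cdot\|_q$. Constants $c,C>0$ never depend on $\varepsilon$, and $f\simeq g$ means $cf\le g\le Cf$.

## 2 Analytical setting

**Wiener algebra.** Let $W^s$ be the Banach algebra with norm

$$
\|f\|_{W^s}=(2\pi)^{-d/2}\int(1+|k|)^s|\widehat f(k)|\,dk,\qquad W=W^0.
$$

We have $\|f\|_\infty\le\|f\|_W$ and $H^{s+2}\subset W^s$. The norm of $W$ is unchanged by dilations of the variable, by multiplication with plane waves, and by unitary Fourier multipliers.

**Eigendecompositions.** The matrix $L(\beta)=A(\beta)-iE$ is Hermitian, and $L(-\beta)=-\overline{L(\beta)}$.

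**Assumption 2.1.**

1. For $\beta\ne0$ the eigenvalues of $L(\beta)$ have constant multiplicity. Thus $L=\sum_\ell\omega_\ell\Pi_\ell$ with distinct smooth eigenvalues $\omega_\ell$ and smooth orthogonal projectors $\Pi_\ell$. We set $\omega=\omega_1(\kappa)$, $c_g=\nabla\omega_1(\kappa)$, $\Pi=\Pi_1(\kappa)$ and $V=\Pi\mathbb C^n$.
2. The matrix $L(3\kappa)-3\omega I$ is invertible.
3. For all $\ell$ and all $\beta\neq0$,
$$
|\nabla\omega_\ell(\beta)-c_g|\ge c\min\big\{1,\ |(\omega_\ell(\beta),\beta)-(\omega,\kappa)|,\ |(\omega_\ell(\beta),\beta)+(\omega,\kappa)|\big\}.
$$

The last condition says that no other linear wave travels along with the pulse.

**Assumption 2.2 (Focusing).** The Hessian $\nabla^2\omega_1(\kappa)$ is positive definite, and there is $\nu\in V\setminus\{0\}$ with $3\Pi T(\nu,\nu,\bar\nu)=i\nu$. If $d=2$, then $\dim V=1$.

For $d=2$, we understand (1.2) as the system for fields independent of $x_3$, with $\mathsf E,\mathsf Q,\mathsf P$ parallel and $\mathsf B$ orthogonal to the $x_3$-axis.

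**Lemma 2.3.** *The system (1.2) satisfies both assumptions if $|\kappa|\ge2$ and $\omega$ is the largest eigenvalue of $L(\kappa)$.*

**Proof.** Put $k=|\beta|$. Apart from constant eigenvalues in $\{0,\pm\sqrt2\}$, the eigenvalues are the roots $z$ of $(k^2-z^2)(1-z^2)=z^2$. These are $\pm\omega_+$ and $\pm\omega_-$, where

$$
\omega_\pm(k)=\tfrac12\Big(\sqrt{1+(k+1)^2}\pm\sqrt{1+(k-1)^2}\Big).
$$

For $k>0$ we have $0<\omega_-<1$ and $\omega_+>\sqrt2$, which gives condition 1.

We also have $\omega_+''>0$, and $\omega_+'$ increases from $0$ to $1$. Hence the Hessian is positive definite, and the gradient of $\omega_+(|\beta|)$ is a homeomorphism onto the open unit ball. This gives condition 3 for $\pm\omega_+$. For the other branches it follows from $|\omega_-'|\le1/\sqrt2<\omega_+'(2)$. The quotient $k^2/\omega_+^2=1-1/(\omega_+^2-1)$ is strictly increasing. Thus $\omega_+(3k)<3\omega_+(k)$, which gives condition 2.

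Finally, let $\nu\in V$ have a real $\mathsf P$-component $\mathsf P_0\perp\kappa$. Its $\mathsf Q$-component is $-i\omega\mathsf P_0$, and elements of $V$ with orthogonal $\mathsf P$-components are orthogonal. Therefore $3\Pi T(\nu,\nu,\bar\nu)=3i\omega|\mathsf P_0|^4|\nu|^{-2}\nu$, and it remains to rescale $\nu$. ∎

From now on both assumptions are in force. After a linear change of $x$, we may also assume $\nabla^2\omega_1(\kappa)=2I$.

**Co-moving coordinates.** Set $\tau=\varepsilon t$, $y=x-c_gt$ and $v(\tau,y)=u(t,x)$. Then

$$
\partial_\tau v+\frac i{\varepsilon^2}H(\varepsilon D)v=T(v),\qquad H(\beta)=L(\beta)-(c_g\cdot\beta)I.\tag{2.1}
$$

The eigenvalues of $H$ are $h_\ell(\beta)=\omega_\ell(\beta)-c_g\cdot\beta$. The group $G(\tau)=\exp(-i\tau H(\varepsilon D)/\varepsilon^2)$ acts isometrically on $W$. The carrier phase is

$$
\theta=\kappa\cdot y/\varepsilon-h_1(\kappa)\tau/\varepsilon^2+\theta_0.
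$$

Initially $\theta_0=0$, but all estimates will be uniform in $\theta_0\in\mathbb R$.

**Envelope and remainder.** Let $B(k)=A(k)-(c_g\cdot k)I$ and $\mathcal L_m=L(m\kappa)-m\omega I$. By $\mathcal L_1^{-1}$ we mean the inverse on $V^\perp$, extended by zero on $V$. To a $V$-valued function $\psi$ we associate the usual correctors

$$
\psi_1=-\mathcal L_1^{-1}B(D)\psi,\qquad\psi_2=-\mathcal L_1^{-1}\big(B(D)\psi_1+3iT(\psi,\psi,\bar\psi)\big),\qquad\psi_3=-i\mathcal L_3^{-1}T(\psi),
$$

and we put

$$
\Psi=\psi e^{i\theta}+c.c.,\qquad\widetilde v=(\psi+\varepsilon\psi_1+\varepsilon^2\psi_2)e^{i\theta}+\varepsilon^2\psi_3e^{3i\theta}+c.c.,\qquad\mathcal V_\psi r=3T(\Psi,\Psi,r).
$$

Let $R\ge1$, and let $\chi_R$ be the indicator function of $\{|k|\le R\}$. Given the exact solution $v$, we *define* its envelope $\psi$ and its remainder $r=v-\widetilde v$ by

$$
\partial_\tau\psi=i\Delta\psi+3\Pi T(\psi,\psi,\bar\psi)+F,\tag{2.2}
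$$

$$
F=\chi_R(D)\,\Pi\big[e^{-i\theta}\,\mathcal V_\psi r\big].\tag{2.3}
$$

The forcing $F$ transfers to the envelope that part of the linearized interaction which travels with the pulse. This is the only part which could make $r$ grow substantially.

**Local well-posedness.** The nonlinearities in (2.1)–(2.3) are continuous in time and Lipschitz on bounded sets of pairs $(v,\psi)$ in $W\times W^4$, and likewise in $W\times H^6$. Hence there is a unique local mild solution. It depends continuously on the data and persists as long as its norm stays bounded. If $p=\psi(0)+\varepsilon p_1$, then

$$
\|r(0)\|_W\le C\varepsilon,\tag{2.4}
$$

where $C$ depends on $\|\psi(0)\|_{W^2}$ and $\|p_1\|_W$.

**Scaling.** We will divide time into steps $[\tau_j,\tau_{j+1}]$, choose scales $\lambda_j\le1$, and use the cutoff $R/\lambda_j$ on the $j$-th step. The rescaled functions

$$
(v_j,\psi_j,r_j)(\tau,y)=\lambda_j\,(v,\psi,r)(\tau_j+\lambda_j^2\tau,\lambda_jy)\tag{2.5}
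$$

again solve (2.1)–(2.3). Their cutoff is $R$, their forcing is $F_j=\lambda_j^3F(\tau_j+\lambda_j^2\tau,\lambda_jy)$, and $\varepsilon$ is replaced by

$$
\varepsilon_j=\varepsilon/\lambda_j.
$$

We may also multiply $\psi_j$ and $F_j$ by a constant phase, since this only changes $\theta_0$.

**Useful inequalities.** From (2.3) we obtain

$$
\|F\|_{W^s}\le CR^s\|\psi\|_W^2\|r\|_W,\qquad\|F\|_{H^6}\le CR^6\|\psi\|_4^2\|r\|_W.\tag{2.6}
$$

Since $e^{i\theta}$ takes every value on the unit circle within distance $C\varepsilon$ of any point, we also have

$$
\|\Psi\|_\infty\ge\|\psi\|_\infty-C\varepsilon\|\psi\|_{W^1}.\tag{2.7}
$$

## 3 Why the remainder stays small while the envelope concentrates

In this section we consider a single rescaled step $[0,\bar\tau]\subset[0,1]$ and omit the index $j$. Throughout, $M\ge1$, and constants depend only on the system and on $(\omega,\kappa)$.

**Lemma 3.1.** *Let $\psi$ solve (2.2) with $\|\psi\|_{W^4}\le M$, $\|F\|_{W^2}\le M^3$ and $\varepsilon M^2\le1$. Then $\|\widetilde v-\Psi\|_W\le C\varepsilon M^3$ and*

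$$
\Big\|\partial_\tau\widetilde v+\frac i{\varepsilon^2}H(\varepsilon D)\widetilde v-T(\widetilde v)-(Fe^{i\theta}+c.c.)\Big\|_W\le C\varepsilon M^5.
$$

**Proof.** The first bound follows from the definitions. Differentiating $H\Pi_1=h_1\Pi_1$ once and twice at $\kappa$ gives

$$
\Pi B(k)\Pi=0,\qquad\Pi B(k)\mathcal L_1^{-1}B(k)\Pi=-|k|^2\Pi.
$$

On the coefficient of $e^{im\theta}$, the linear operator in (2.1) acts as $\partial_\tau+i\varepsilon^{-2}\mathcal L_m+i\varepsilon^{-1}B(D)$. By these identities, (2.2) and the choice of the correctors, all terms of orders $\varepsilon^{-2}$, $\varepsilon^{-1}$ and $1$ cancel. What remains is $T(\Psi)-T(\widetilde v)$ plus

$$
\big(\varepsilon\partial_\tau\psi_1+\varepsilon^2\partial_\tau\psi_2+i\varepsilon B(D)\psi_2\big)e^{i\theta}+\big(\varepsilon^2\partial_\tau\psi_3+i\varepsilon B(D)\psi_3\big)e^{3i\theta}+c.c.
$$

Since $\|\partial_\tau\psi\|_{W^2}\le CM^3$, each term is $O(\varepsilon M^5)$ in $W$. ∎

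For small $\varepsilon R$, let $P_R$ be the projector with symbol

$$
\chi_R(k-\kappa/\varepsilon)\,\Pi_1(\varepsilon k)+\chi_R(k+\kappa/\varepsilon)\,\overline{\Pi_1(-\varepsilon k)}.
$$

Waves with different group velocities interact only weakly. This principle is well known; see [1, 14, 17]. We need a version in the operator norm of $W$, with no smoothness or localization of the incoming wave. Let $X=W^1\cap L^4$.

**Lemma 3.2.** *Let $\phi\in C^1([0,\bar\tau],X)$ with $\|\phi\|_X+\|\partial_\tau\phi\|_X\le M$. If $\varepsilon R$ is sufficiently small, then*

$$
\mathcal A(\tau)=\int_0^\tau G(-\sigma)(I-P_R)\mathcal V_\phi(\sigma)G(\sigma)\,d\sigma
$$

*satisfies $\|\mathcal A(\tau)\|_{W\to W}\le CM^2R^{-1/4}$ on $[0,\bar\tau]$.*

**Proof.** The operator $\mathcal V_\phi$ is multiplication by $\sum_{m=0,\pm2}e^{im\theta}U_m$, where the matrices $U_m$ are quadratic in $(\phi,\bar\phi)$. Fix $m$ and set

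$$
g(\eta)=|\widehat U_m(0,\eta)|+\int_0^{\bar\tau}|\partial_\tau\widehat U_m(\tau,\eta)|\,d\tau.
$$

Plancherel's theorem and the algebra property give $\|g\|_2+\|(1+|\eta|)g\|_1\le CM^2$.

The symbol of $I-P_R$ is $\sum_\ell1_{\Omega_\ell}(k)\Pi_\ell(\varepsilon k)$. Here $\Omega_\ell$ is $\mathbb R^d\setminus\{0\}$ with the ball $|k\mp\kappa/\varepsilon|\le R$ removed whenever $\omega_\ell(\pm\kappa)=\pm\omega$. By condition 3 of Assumption 2.1,

$$
|\nabla h_\ell(\varepsilon k)|\ge c\varepsilon R\qquad\text{for }k\in\Omega_\ell.\tag{3.1}
$$

Insert the eigendecomposition into both factors $G$. In Fourier space, $\mathcal A(\tau)$ becomes a finite sum of integral operators which send the frequency $k'$ to $k=k'+m\kappa/\varepsilon+\eta$. Put

$$
\Phi(\eta)=\varepsilon^{-2}\big(h_\ell(\varepsilon k)-mh_1(\kappa)-h_{\ell'}(\varepsilon k')\big).
$$

Integrating by parts in $\sigma$ when $|\Phi|\ge1$, we bound the kernels by

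$$
C\,1_{\Omega_\ell}(k)\Big|\int_0^\tau e^{i\sigma\Phi(\eta)}\widehat U_m(\sigma,\eta)\,d\sigma\Big|\le C\,1_{\Omega_\ell}(k)\frac{g(\eta)}{(1+\Phi(\eta)^2)^{1/2}}.\tag{3.2}
$$

It suffices to estimate the integral of (3.2) over $\eta$, uniformly in $k'$.

Restrict $\Phi$ to a line parallel to the $\mu$-th axis which avoids $k=0$. If $\Phi(\eta)=z$, then $\det(H(\varepsilon k)-z'I)=0$, where $z'$ is an affine function of $z$. This determinant is a polynomial of degree at most $n$ in $\eta_\mu$. It vanishes identically for at most $n$ values of $z'$. Thus almost every value is taken at most $n$ times on the line, and the area formula gives

$$
\int_{\mathbb R}\frac{|\partial_\mu\Phi|}{1+\Phi^2}\,d\eta_\mu\le n\pi.
$$

By (3.1), for every $k\in\Omega_\ell$ some partial derivative satisfies $|\partial_\mu\Phi|\ge cR$. Fubini's theorem therefore yields

$$
\int_{|\eta|\le R^{1/4}}\frac{1_{\Omega_\ell}(k)}{1+\Phi^2}\,d\eta\le CR^{(d-1)/4-1}\le CR^{-1/2}.
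$$

By Cauchy–Schwarz, the integral of (3.2) over $|\eta|\le R^{1/4}$ is at most $CM^2R^{-1/4}$. The weighted $L^1$ bound for $g$ gives the same estimate on the complement. ∎

**Proposition 3.3.** *There is a constant $C_0\ge2$ with the following property. Let $(v,\psi)$ solve (2.1)–(2.3) on $[0,\bar\tau]$, and let $\phi$ be as in Lemma 3.2. Suppose that $\|\psi\|_{W^4}\le M$ and $\|\psi-\phi\|_W\le R^{-1/4}$ on this interval, and that*

$$
\vartheta:=C_0M^4R^{-1/4}\le1,\qquad\varepsilon\le R^{-4},\qquad\|r(0)\|_W\le R^{-4}.
$$

*Then*

$$
\sup_{[0,\bar\tau]}\|r\|_W\le(1+\vartheta)\|r(0)\|_W+C_0M^5\varepsilon.\tag{3.3}
$$

**Proof.** The right-hand side of (3.3) is less than $R^{-3}$. By continuity, we may therefore assume $\bar r:=\sup\|r\|_W\le R^{-3}$. For large $C_0$, (2.6) shows that Lemma 3.1 applies, and $\varepsilon R$ is small enough for Lemma 3.2. Write

$$
\partial_\tau r+\frac i{\varepsilon^2}H(\varepsilon D)r=(I-P_R)\mathcal V_\phi r+\mathcal E.
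$$

Apart from the residual in Lemma 3.1, $\mathcal E$ consists of three terms:

$$
\begin{aligned}
\|T(\widetilde v+r)-T(\widetilde v)-\mathcal V_\psi r\|_W&\le C(\varepsilon M^4+M\bar r)\,\bar r,\\
\|P_R\mathcal V_\psi r-(Fe^{i\theta}+c.c.)\|_W&\le C\varepsilon RM^2\,\bar r,\\
\|(I-P_R)(\mathcal V_\psi-\mathcal V_\phi)r\|_W&\le CMR^{-1/4}\,\bar r.
\end{aligned}
$$

The second line uses $|\Pi_1(\varepsilon k)-\Pi|\le C\varepsilon R$ for $|k-\kappa/\varepsilon|\le R$. Hence

$$
\|\mathcal E\|_W\le CM^4R^{-1/4}\bar r+CM^5\varepsilon.
$$

The function $z=G(-\tau)r$ is $C^1$ with values in $W$. It solves $z'=\mathcal A'z+G(-\tau)\mathcal E$, so that $\|z'\|_W\le CM^2\bar r+\|\mathcal E\|_W$. Integration by parts gives

$$
z(\tau)=z(0)+\mathcal A(\tau)z(\tau)-\int_0^\tau\mathcal Az'\,d\sigma+\int_0^\tau G(-\sigma)\mathcal E\,d\sigma.\tag{3.4}
$$

By Lemma 3.2, $\bar r\le\|r(0)\|_W+CM^4R^{-1/4}\bar r+CM^5\varepsilon$. This implies (3.3) if $C_0\ge2C$. ∎

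The growth factor $1+\vartheta$ can be made as close to one as we wish, even though the pulse is large. The price is polynomial in $M$ and $1/\vartheta$.

## 4 Collapse for $d=2$

Since $\dim V=1$, we write $\psi=a\nu$ and $F=f\nu$. Then (2.2) reads

$$
\partial_\tau a=i\Delta a+i|a|^2a+f.\tag{4.1}
$$

In this section, $a$ is continuous and $f$ is piecewise continuous with values in $H^6$. We use the real scalar product $(g,h)=\operatorname{Re}\int g\bar h$ and the skew-adjoint operator $\Lambda=1+y\cdot\nabla$. Energy and momentum are

$$
\mathcal H(a)=\tfrac12\|\nabla a\|_2^2-\tfrac14\|a\|_4^4,\qquad\mathcal P(a)=(\nabla a,ia).
$$

Let $Q$ be the positive, radial, decaying solution of $\Delta Q-Q+Q^3=0$. We quote three results; (F1) and (F3) are restated in [26, Section 1].

**(F1) Log-log blow-up** [20–22, 24]. Let $\mathcal O_\alpha$ be the set of $a_0\in H^6$ with $\|a_0\|_2^2<\|Q\|_2^2+\alpha$ for which the solution $a^0$ of (1.4) blows up at a finite time $\tau_*$, with

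$$
\|\nabla a^0(\tau)\|_2^2\simeq\frac{\log|\log(\tau_*-\tau)|}{\tau_*-\tau}\qquad\text{as }\tau\to\tau_*.\tag{4.2}
$$

For small $\alpha>0$ this set is open. It contains every $a_0\in H^6$ with $\|a_0\|_2^2<\|Q\|_2^2+\alpha$ and $\mathcal H(a_0)<0$.

**(F2) Variational structure** [24, 25]. For each $\delta'>0$ there is $\alpha>0$ with the following property. If

$$
a\ne0,\qquad\|a\|_2^2\le\|Q\|_2^2+2\alpha,\qquad\mathcal H(a)\le\alpha\|\nabla a\|_2^2,\tag{4.3}
$$

then $\|\mu e^{-i\varphi}a(\xi+\mu\,\cdot)-Q\|_{H^1}\le\delta'$ for some $\mu>0$, $\varphi\in\mathbb R$ and $\xi\in\mathbb R^2$.

**(F3) Spectral property** [12]. For $g=g_1+ig_2\in H^1$ set

$$
\|g\|_*^2=\int\big(|\nabla g|^2+|g|^2e^{-|y|}\big),\qquad\mathfrak q(g)=\int\big(|\nabla g|^2+Q\,(y\cdot\nabla Q)(3g_1^2+g_2^2)\big).
$$

If $g_1\perp Q,\Lambda Q,y_1Q,y_2Q$ and $g_2\perp\Lambda Q,\Lambda^2Q,\partial_1Q,\partial_2Q$, then $\mathfrak q(g)\ge c\|g\|_*^2$.

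### 4.1 Bounds on the envelope

Proposition 3.3 requires control of four derivatives of the envelope. The first lemma shows that higher norms grow only polynomially with the number of steps. It adapts to (4.1) an estimate of the type proved in [5, 23].

**Lemma 4.1.** *There are $c_0\in(0,1]$ and $C$ such that the following holds. Let $a$ solve (4.1) on $[0,\bar\tau]\subset[0,c_0]$, with $\|a(0)\|_2\le2\|Q\|_2$, $\|\nabla a(0)\|_2\le1$ and $\|f\|_{H^6}\le1$. Set $\Gamma=\max\{1,\|\nabla^6a\|_2^{1/5}\}$. Then*

$$
\|\nabla a(\tau)\|_2\le\tfrac32,\qquad\Gamma(\tau)\le\Gamma(0)+C.
$$

**Proof.** As long as $\|\nabla a\|_2\le2$, the function $|a|^2a$ and its gradient are bounded in $L^{4/3}$. The Strichartz estimates [7] give $\|\nabla a(\tau)\|_2\le1+C\tau^{3/4}$, which proves the first claim for small $c_0$. They also bound $a$ and $\nabla a$ in $L^4_\tau L^4_y$, and hence $a$ in $L^4_\tau L^\infty_y$.

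Put $\Gamma_0=\Gamma(0)$. We combine $\||a|^2a\|_{H^m}\le C\|a\|_\infty^2\|a\|_{H^m}$ with Gronwall's lemma, the Strichartz estimates and interpolation. This gives

$$
\|\nabla^ma\|_{L^\infty L^2}+\|\nabla^ma\|_{L^4L^4}\le C\Gamma_0^{\max\{m-1,0\}},\qquad0\le m\le6.
$$

Consider a space-time integral of four factors $a$ or $\bar a$ carrying twelve derivatives in total and at most six each. If at least three factors are differentiated, the integral is $O(\Gamma_0^9)$.

Let $w$ be a component of the tensor $\nabla^5a$. In the time derivative of $\|\nabla w\|_2^2$, the term containing $|a|^2|\nabla w|^2$ cancels. Up to $O(\Gamma_0^9)$, the increment of $\|\nabla w\|_2^2$ is therefore bounded by twice the modulus of

$$
\iint a^2\,\nabla\bar w\cdot\nabla\bar w=-\iint a^2\bar w\,\Delta\bar w+O(\Gamma_0^9).
$$

We use (4.1) to replace $\Delta\bar w$ by $i\partial_\tau\bar w$, integrate by parts in time, and use (4.1) again for $\partial_\tau a$. Three kinds of terms result.

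- The boundary terms are at most $\|a\|_4^2\|w\|_4^2\le C\|w\|_2\|\nabla w\|_2\le C\Gamma_0^9$.
- The integral $\iint a\,\Delta a\,\bar w^2$ has three differentiated factors.
- All other terms are bounded by $C\int(1+\|a\|_\infty^4)(1+\|a\|_{H^5}^2)\,d\tau\le C\Gamma_0^8$.

Hence $\Gamma^{10}\le\Gamma_0^{10}+C\Gamma_0^9$, and the second claim follows. ∎

Next we derive the local virial inequality of Merle and Raphaël [20] in the presence of forcing. A simple profile suffices for our purpose. Let $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. Let $Q^{(1)}$ be the radial decaying solution of $L_+Q^{(1)}=|y|^2Q/4$, and set

$$
Q_b=e^{-ib|y|^2/4}(Q+b^2Q^{(1)}).
$$

Call a function *localized* if it and its derivatives are $O(e^{-3|y|/4})$. The profile $Q_b$ depends smoothly on $b$ in this class. With $\mathcal H'(w)=-\Delta w-|w|^2w$, substitution gives

$$
\mathcal H'(Q_b)=-Q_b+ib\Lambda Q_b+O(b^4),\tag{4.4}
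$$

with a localized error.

Fix a small $\delta>0$, and then a sufficiently small $\alpha$. By (F2) and the implicit function theorem, every $a$ satisfying (4.3) has a decomposition

$$
a(y)=\frac{e^{i\varphi}}\mu\,w\Big(\frac{y-\xi}\mu\Big),\qquad w=Q_b+g,\qquad|b|+\|g\|_{H^1}\le\delta,\tag{4.5}
$$

$$
(g,\Lambda Q_b)=(g,y_1Q_b)=(g,y_2Q_b)=(g,i\Lambda Q_b)=(g,i\Lambda^2Q_b)=0.\tag{4.6}
$$

Indeed, at $b=0$ the pairing of these five functions with $\Lambda Q,\partial_1Q,\partial_2Q,i|y|^2Q,iQ$ is a triangular matrix with nonzero diagonal. The parameters depend continuously on $a\in H^1$, and they are piecewise $C^1$ along solutions of (4.1). Moreover, $\mu\simeq\|\nabla a\|_2^{-1}$. We define $s$ by $ds/d\tau=\mu^{-2}$ and put $\widetilde f=\mu^3e^{-i\varphi}f(\xi+\mu\,\cdot)$.

**Lemma 4.2.** *Let $a$ solve (4.1) and satisfy (4.3). Let $\zeta$ be a function with $|\mathcal H(w)|+|\mathcal P(w)|+\|\widetilde f\|_2\le\zeta\le\delta$. If $\delta$ is small, then*

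$$
b_s\ge c\|g\|_*^2-C_1(b^4+\zeta),\tag{4.7}
$$

$$
\Big|\log\frac{\mu(s_2)}{\mu(s_1)}+\int_{s_1}^{s_2}b\,ds\Big|\le C_1\delta+C_1\int_{s_1}^{s_2}(b^2+\zeta)\,ds\qquad(s_1\le s_2),\tag{4.8}
$$

*with absolute constants $c$ and $C_1$.*

**Proof.**

**Step 1: Equations for the parameters.** Put $m_1=\mu_s/\mu+b$, $m_2=\varphi_s-1$ and $m_3=\xi_s/\mu$. Then

$$
w_s=\mathcal G+m_1\Lambda w-im_2w+m_3\cdot\nabla w+\widetilde f,\qquad\mathcal G=-i\mathcal H'(w)-iw-b\Lambda w.\tag{4.9}
$$

For localized $h$ we have $|(g,h)|\le C\|g\|_*$. The Gagliardo–Nirenberg inequality gives

$$
\int\big(|g|^3|h|+|g|^4\big)\le C\delta\|g\|_*^2.\tag{4.10}
$$

Together with (4.4), this yields

$$
(\mathcal G,h)=(L_-g_2-iL_+g_1,h)+O(b^4+|b|\|g\|_*+\|g\|_*^2).\tag{4.11}
$$

Differentiating (4.6) gives a linear system for $b_s$ and the $m_i$, whose matrix is $O(\delta)$-close to a fixed invertible one. Hence

$$
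|b_s|+|m_1|+|m_2|+|m_3|\le C(\|g\|_*+b^4+\zeta).\tag{4.12}
$$

**Step 2: Coercivity.** Write $\mathfrak e=\delta\|g\|_*+b^4+\zeta$. By scaling, $(\mathcal H'(h),\Lambda h)=2\mathcal H(h)$ for Schwartz functions $h$. Thus (4.4) gives $\mathcal H(Q_b)=O(b^4)$. Expanding around $Q_b$ and using (4.4) and (4.6), we find

$$
\mathcal H(w)=-(g,Q_b)+O(b^4+\|g\|_*^2),\qquad\mathcal P(w)=2(\nabla Q_b,ig)+O(\delta\|g\|_*).
$$

These identities and (4.6) show that all eight scalar products in (F3) are $O(\mathfrak e)$. We can make them vanish by subtracting from $g$ a combination of fixed test functions with coefficients $O(\mathfrak e)$. Therefore

$$
\mathfrak q(g)\ge c\|g\|_*^2-C\mathfrak e^2.\tag{4.13}
$$

Now differentiate $(g,y_iQ_b)=0$. Parity, (4.11), (4.12) and $L_-(y_iQ)=-2\partial_iQ$ give

$$
|m_3|\le C|(g_2,\nabla Q)|+C\mathfrak e\le C\mathfrak e.\tag{4.14}
$$

**Step 3: Proof of (4.7).** Pair (4.9) with $i\Lambda Q_b$. By (4.6), both $(\Lambda w,i\Lambda Q_b)$ and $(iw,i\Lambda Q_b)$ vanish. Moreover, $(\nabla Q_b,i\Lambda Q_b)=0$ by parity, and $(g_s,i\Lambda Q_b)=-b_s(g,i\Lambda\partial_bQ_b)$. We obtain

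$$
\big(\tfrac14\|yQ\|_2^2+O(\delta)\big)b_s=\mathcal D(g)+O(|m_3|\|g\|_*+\zeta),
$$

where $\mathcal D(g)=2\mathcal H(Q_b+g)-(\mathcal H'(Q_b+g),\Lambda Q_b)$.

The functional $\mathcal D$ is a continuous polynomial on $H^1$. On Schwartz functions it equals $(\mathcal H'(Q_b+g),\Lambda g)$, so it has no constant term. Its linear term is $-(\Lambda\mathcal H'(Q_b),g)$, which is $O(b^4)$ by (4.4) and (4.6). After an integration by parts, its quadratic term is

$$
\|\nabla g\|_2^2+\int|g|^2\,y\cdot\nabla|Q_b|^2+\tfrac12\operatorname{Re}\int\bar g^2\,y\cdot\nabla(Q_b^2)=\mathfrak q(g)+O(\delta\|g\|_*^2).
$$

The higher terms, read off from the definition of $\mathcal D$, are covered by (4.10). Now (4.13) and (4.14) imply (4.7).

**Step 4: Proof of (4.8).** Set $J=(w-Q,|y|^2Q)/\|yQ\|_2^2$, so that $J=O(\delta)$. Pair (4.9) with $|y|^2Q$. We have $L_-(|y|^2Q)=-4\Lambda Q$ and $(\Lambda Q,|y|^2Q)=-\|yQ\|_2^2$, while $(g_2,\Lambda Q)=O(|b|\|g\|_*)$ by (4.6). Hence (4.11) and (4.12) give

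$$
|J_s+m_1|\le C(b^2+\|g\|_*^2+\zeta).
$$

Integrate this inequality, and bound $\int\|g\|_*^2\,ds$ by integrating (4.7). ∎

From now on we assume $C_1\delta\le1/4$. For a solution of (4.1), we measure the smallest width so far and the elapsed nonlinear time by

$$
\lambda(\tau)=\min_{\sigma\le\tau}\,\min\{1,\|\nabla a(\sigma)\|_2^{-1}\},\qquad S(\tau)=\int_0^\tau\lambda^{-2}\,d\sigma.\tag{4.15}
$$

The next result says that a forcing which is polynomially small in the nonlinear time cannot stop the collapse.

**Proposition 4.3.** *For every $a_0\in\mathcal O_\alpha$ there are $c,C,N_0>0$ with the following property. Let $N\ge N_0$, and let $a$ solve (4.1) on $[0,\bar\tau]$ with $a(0)=a_0$ and*

$$
S(\bar\tau)\le N,\qquad\lambda^2\|f\|_2+\lambda^3\|\nabla f\|_2\le N^{-3}.\tag{4.16}
$$

*Then $\lambda\le C\exp(-cS^{2/3})$ on $[0,\bar\tau]$. Whenever $\lambda\le c$, the decomposition (4.5) holds with $\mu\simeq\lambda$.*

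**Proof.**

**Step 1: The unforced solution.** Near $\tau_*$, Lemma 4.2 applies to $a^0$ with $\zeta=C\mu$, because energy and momentum are conserved. By (4.2) we have $s\to\infty$ and $s\le C|\log(\tau_*-\tau)|^2$. Hence $\mu\le Ce^{-c\sqrt s}$.

If $b\le1/s$ held for all large $s$, then $b+C_1b^2\le2/s$, and (4.8) would give $\mu\ge cs^{-2}$. This is impossible. Consequently there are arbitrarily small $b_0>0$, with corresponding times $\tau'<\tau_*$, such that

$$
b(\tau')>b_0,\qquad\mu(\tau')<b_0^5.\tag{4.17}
$$

We fix such a pair, with $b_0$ small in terms of $\alpha$, $\delta$ and $a_0$.

**Step 2: The initial interval.** As long as $\|\nabla a\|_2$ is bounded, (4.16) gives $\|f\|_{H^1}\le CN^{-3}$. By continuous dependence in $H^1$ [7], $a$ is arbitrarily close to $a^0$ on $[0,\min\{\tau',\bar\tau\}]$ for large $N$. On this interval $S$ and $1/\lambda$ are bounded, so the assertions are trivial there.

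We may thus assume $\bar\tau>\tau'$. For large $N$, (4.17) also holds for $a$, and the $L^2$ norm, energy and momentum of $a(\tau')$ are close to those of $a_0$. We normalize $s(\tau')=0$.

**Step 3: Bootstrap.** Define

$$
\underline b(s)=(b_0^{-3}+9C_1s)^{-1/3},\qquad\zeta=|\mathcal H(w)|+|\mathcal P(w)|+N^{-3}(1+\mu/\lambda)^3.
$$

The last term of $\zeta$ dominates $\|\widetilde f\|_{H^1}$. Consider the maximal interval starting at $\tau'$ on which (4.3) holds and $\zeta\le\underline b^4$. Both conditions hold strictly at $\tau'$.

Wherever $b=\underline b$, (4.7) gives $b_s\ge-2C_1\underline b^4>\underline b_s$. Hence $b\ge\underline b$ on this interval, and (4.8) yields

$$
\mu(s_2)\le2\mu(s_1)\exp\Big(-\frac12\int_{s_1}^{s_2}\underline b\,ds\Big),\qquad s_1\le s_2.\tag{4.18}
$$

Thus $\mu$ is almost decreasing. It follows that $\mu\simeq\lambda$ and $s\simeq S-S(\tau')\le N$, with constants independent of $N$. In particular,

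$$
\int\|\widetilde f\|_{H^1}\,ds\le CN^{-2},\qquad\underline b^4\ge cN^{-4/3}.
$$

Since $(\log\underline b^4)_s=-12C_1\underline b^3\ge-\underline b/2$, the inequalities (4.17) and (4.18) also give $\mu\le2b_0\underline b^4$.

From (4.1) we have

$$
\big|\partial_s\|a\|_2^2\big|+\mu\,|\partial_s\mathcal P(a)|+\mu^2|\partial_s\mathcal H(a)|\le C\|\widetilde f\|_{H^1}.
$$

We integrate this, using (4.18), $\mathcal H(w)=\mu^2\mathcal H(a)$ and $\mathcal P(w)=\mu\mathcal P(a)$. The $L^2$ norm changes by $O(N^{-2})$, and

$$
\zeta\le\big(1+|\mathcal H(a_0)|+|\mathcal P(a_0)|\big)\mu+CN^{-2}\le\tfrac12\underline b^4
$$

for small $b_0$ and large $N$. Both bootstrap conditions therefore hold strictly, and the interval extends to $\bar\tau$. The assertions follow from (4.18) with $s_1=0$. ∎

### 4.2 Collapse of the exact solution

We can now prove the first main result. No effort has been made to optimize the logarithmic exponents.

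**Theorem 4.4 (Collapse for $d=2$).** *Let $d=2$, let Assumptions 2.1 and 2.2 hold, and set $K=4000$. For every sufficiently small $\delta>0$ there is $\alpha>0$ with the following property. Let $a_0\in\mathcal O_\alpha$ and $p=a_0\nu+\varepsilon p_1$, with $p_1$ bounded in $W$ uniformly in $\varepsilon$.*

*For all sufficiently small $\varepsilon$, the solution of (1.1) exists on an interval $[0,\tau_\varepsilon/\varepsilon]$, where $\tau_\varepsilon\to\tau_*$ as $\varepsilon\to0$, and*

$$
\|u(\tau_\varepsilon/\varepsilon)\|_\infty\ge c\,\varepsilon^{-1}|\log\varepsilon|^{-K}.
$$

*Moreover, there is an envelope $a\in C([0,\tau_\varepsilon],H^6)$ with $a(0)=a_0$, whose width (4.15) decreases to $\lambda(\tau_\varepsilon)=\varepsilon|\log\varepsilon|^K$, such that*

$$
\big\|v(\tau)-\big(a(\tau)\nu e^{i\theta}+c.c.\big)\big\|_W\le\frac C{\lambda(\tau)}\cdot\frac{\varepsilon|\log\varepsilon|^{157}}{\lambda(\tau)}\qquad\text{on }[0,\tau_\varepsilon].\tag{4.19}
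$$

*The final envelope $a(\tau_\varepsilon)$ has the form (4.5) with $\mu\simeq\varepsilon|\log\varepsilon|^K$.*

**Proof.**

**Step 1: Construction.** Put

$$
l=|\log\varepsilon|,\qquad N=l^2,\qquad M=l^{31},\qquad R=l^{508}.
$$

Starting from $\tau_0=0$ and $\psi(0)=a_0\nu$, define recursively $\lambda_j=\lambda(\tau_j)$ and $\tau_{j+1}=\tau_j+c_0\lambda_j^2$. On the $j$-th step, solve (2.1)–(2.3) with cutoff $R/\lambda_j$. Let $[0,\tau_\varepsilon)$ be the maximal interval on which this construction is possible and

$$
\lambda>\varepsilon l^K,\qquad S<N,\qquad\lambda^2\|r\|_W<\varepsilon l^{158}.\tag{4.20}
$$

The quantities in (4.20) are continuous, and the inequalities hold initially by (2.4). Each complete step increases $S$ by at least $c_0$, so there are at most $CN$ steps. The numbers $\varepsilon_j$ are nondecreasing and smaller than $l^{-K}$.

**Step 2: The envelope.** Write $\psi_j=a_j\nu$ and $F_j=f_j\nu$. As long as $\|\nabla a_j\|_2\le2$ and $\|a_j\|_2\le2\|Q\|_2$, we have $\lambda\ge\lambda_j/2$. Then (4.20) and (2.6) give

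$$
\|r_j\|_W\le4l^{158}\varepsilon_j,\qquad\|f_j\|_{H^6}\le CR^6l^{158-K}\le\tfrac12N^{-3}.\tag{4.21}
$$

Lemma 4.1 improves the gradient bound to $3/2$. The total change of the $L^2$ norm over all steps is $O(N^{-2})$. By continuity and induction, (4.21) therefore holds throughout.

Passing from $a_j(c_0)$ to $a_{j+1}(0)$ does not increase $\Gamma$, because $\lambda_{j+1}\le\lambda_j$. Lemma 4.1 thus gives $\|a_j\|_{H^6}\le CN^5$, and (4.1) gives $\|\partial_\tau a_j\|_{H^4}\le CN^{15}$. For small $\varepsilon$ it follows that

$$
\|\psi_j\|_{W^4}+\|\psi_j\|_X+\|\partial_\tau\psi_j\|_X\le M.
$$

**Step 3: The remainder.** Proposition 3.3 applies on every step, with $\phi=\psi_j$ and $\vartheta=C_0l^{-3}\le1/N$. Since $\|r_{j+1}(0)\|_W\le\|r_j(c_0)\|_W$, iteration of (3.3) gives

$$
\|r_j\|_W\le(1+1/N)^{CN}\big(\|r_0(0)\|_W+CNM^5\varepsilon_j\big)\le Cl^{157}\varepsilon_j.
$$

This improves the third inequality in (4.20). Together with Lemma 3.1, it proves (4.19).

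**Step 4: The final width.** By (4.21), the hypotheses (4.16) hold. Proposition 4.3 yields $\varepsilon\le\lambda\le C\exp(-cS^{2/3})$, and hence $S\le Cl^{3/2}\le N/2$. This improves the second inequality in (4.20).

Steps 2 and 3 bound $(v,\psi)$ in $W\times H^6$, so the solution extends beyond $\tau_\varepsilon$. By maximality, $\lambda(\tau_\varepsilon)=\varepsilon l^K$. Proposition 4.3 gives the asserted form of $a(\tau_\varepsilon)$, and in particular $\|a(\tau_\varepsilon)\|_\infty\ge c/\lambda(\tau_\varepsilon)$. The lower bound for $u$ follows from (4.19) and from (2.7) in rescaled variables.

**Step 5: The final time.** Fix any $\tau'<\tau_*$. As in Step 2 of Proposition 4.3, $a\to a^0$ in $C([0,\tau'],H^1)$, and $\tau_\varepsilon>\tau'$ for small $\varepsilon$. Furthermore,

$$
\tau_\varepsilon-\tau'=\int_{S(\tau')}^{S(\tau_\varepsilon)}\lambda^2\,dS\le\lambda(\tau')\int_0^\infty Ce^{-cS^{2/3}}\,dS\le\frac C{\|\nabla a(\tau')\|_2},
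$$

with $C$ independent of $\tau'$. Letting first $\varepsilon\to0$ and then $\tau'\to\tau_*$ proves $\tau_\varepsilon\to\tau_*$. ∎

**Remark 4.5.** The threshold $\|Q\|_2$ is sharp. The theorem applies to $a_0=(1+\eta)Q$ for every small $\eta>0$. If instead $a_0\in H^6$ and $\|a_0\|_2<\|Q\|_2$, the solution of (1.4) is global [25]. Lemma 3.1 with $F=0$ and Gronwall's lemma then show that $u$ stays bounded as $\varepsilon\to0$ on every interval $[0,t_{\rm end}/\varepsilon]$.

## 5 Collapse for $d=3$

In this section $V$ may have any dimension, so both polarizations of (1.2) are included. Up to a rescaling of the profile, the main theorem of [10] states the following. There are $\varkappa>0$ and a nonzero radial function $\Theta\in C^\infty\cap L^4\cap\dot H^1(\mathbb R^3)$ such that

$$
a^*(\tau,y)=\lambda^{-1-i\varkappa}\,\Theta(y/\lambda),\qquad\lambda=\lambda(\tau):=\sqrt{1-\tau},\tag{5.1}
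$$

solves the equation in (1.4) for all $\tau<1$. Hence $\phi=a^*\nu$ solves (2.2) with $F=0$.

### 5.1 Bounds on the envelope

**Lemma 5.1.** *We have $\nabla\Theta\in H^m$ for all $m$. Consequently $\phi\in C^1([0,3/4],W^4\cap L^4)$.*

**Proof.** Suppose that $\nabla\Theta\in H^m$, which is true for $m=0$. Apply the radial inequality $|y|^{1/2}|h(y)|\le C\|\nabla h\|_2$ to $h=|\nabla^j\Theta|$. Since $\Theta$ is smooth, this gives $|\nabla^j\Theta|\le C(1+|y|)^{-1/2}$ for $j\le m$.

The function $\Xi=|\Theta|^2\Theta$ lies in $L^2$. By the product rule, $(1+|y|)\nabla^j\Xi\in L^2$ for $1\le j\le m+1$. For $\tau\le1/2$, the function $q=|a^*|^2a^*$ therefore satisfies

$$
\|\nabla q\|_2\le C\lambda^{-5/2},\qquad\|\partial_\tau q\|_{H^m}\le C\lambda^{-7/2}.
$$

Both bounds are integrable as $\tau\to-\infty$, and $\|\nabla a^*\|_2=C\lambda^{-1/2}$ tends to zero. Duhamel's formula thus gives

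$$
a^*(\tau)=i\int_0^\infty e^{i\sigma\Delta}q(\tau-\sigma)\,d\sigma\qquad\text{in }\dot H^1.
$$

Differentiating in $\tau$ shows that $\partial_\tau a^*\in H^m$. By the equation, $\Delta\Theta\in H^m$, and so $\nabla\Theta\in H^{m+1}$.

Since $|k|^{-1}$ is locally square integrable in $\mathbb R^3$, it follows that $\Theta\in W^s$ for all $s$. The last assertion follows from (5.1) and $\partial_\tau a^*=i\Delta a^*+iq$. ∎

Regard $Y=W^4(\mathbb R^3,V)$ as a real Banach space. Define

$$
\mathcal Sh=2^{-1-i\varkappa}h(\cdot/2),\qquad\mathcal R(\psi(0))=\mathcal S\psi(3/4),
$$

where $\psi$ solves (2.2) with $F=0$. Then $\|\mathcal S\|_{Y\to Y}\le1/2$, and $\phi_0=\Theta\nu$ is a fixed point of $\mathcal R$.

The nonlinearity in (2.2) is a bounded polynomial on $Y$. Hence $\mathcal R$ is smooth near $\phi_0$. For the same reason, the solution on $[0,3/4]$ is a Lipschitz function of $(\psi(0),F)\in Y\times L^\infty_\tau Y$ near $(\phi_0,0)$. Let $\mathcal M=\mathcal R'(\phi_0)$.

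**Lemma 5.2.** *The operator $\mathcal M-\mathcal Se^{3i\Delta/4}$ is compact on $Y$. Hence the spectrum of $\mathcal M$ outside the closed disc of radius $1/2$ consists of isolated eigenvalues of finite multiplicity.*

**Proof.** The linearized equation is $\partial_\tau h=i\Delta h+U_+h+U_-\bar h$, with $U_\pm\in C([0,3/4],W^4)$. For $z=e^{-i\tau\Delta}h$ it takes the form $z'=\mathcal K'(\tau)z$, where

$$
\mathcal K(\tau)z=\int_0^\tau e^{-i\sigma\Delta}\big(U_+e^{i\sigma\Delta}z+U_-e^{-i\sigma\Delta}\bar z\big)\,d\sigma.
$$

After absorbing the weight, the two terms become integral operators on $L^1$ with kernels

$$
K_\pm(k',k'+\eta)=(2\pi)^{-3/2}\frac{(1+|k'+\eta|)^4}{(1+|k'|)^4}\int_0^\tau e^{i\sigma(|k'+\eta|^2\mp|k'|^2)}\widehat U_\pm(\sigma,\eta)\,d\sigma.
$$

They are dominated by the integrable function $(1+|\eta|)^4\int|\widehat U_\pm|\,d\sigma$. In particular, $k'\mapsto K_\pm(k',\cdot)$ is continuous with values in $L^1$.

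Let $|k'|\to\infty$ along a sequence for which $k'/|k'|$ converges. The modulus of the phase then tends to infinity for every $\eta$ outside a plane. The Riemann–Lebesgue lemma and dominated convergence give $\|K_\pm(k',\cdot)\|_1\to0$. Thus the family $\{K_\pm(k',\cdot)\}_{k'}$ is precompact in $L^1$. The image of the unit ball lies in the closed convex hull of a compact set, so $\mathcal K(\tau)$ is compact.

Since $\mathcal K$ is norm continuous in $\tau$, the set $\{\mathcal K(\tau)z:\tau\le3/4,\ \|z\|_Y\le1\}$ is precompact. As in (3.4),

$$
z(3/4)-z(0)=\mathcal K(3/4)z(3/4)-\int_0^{3/4}\mathcal Kz'\,d\sigma,
$$

and $\|z\|_Y+\|z'\|_Y\le C\|z(0)\|_Y$. Hence $z(0)\mapsto z(3/4)-z(0)$ is compact, which proves the first claim. It follows that the essential spectral radius of $\mathcal M$ is at most $1/2$. ∎

We control the finitely many expanding directions by a topological argument, as is customary in blow-up constructions; see [6].

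**Lemma 5.3.** *Let $\rho>1/2$, and suppose that $\mathcal M$ has no spectrum of modulus $\rho$. Then there are a finite-dimensional real space $Z_\rho\subset C_c^\infty(\mathbb R^3,V)$, an equivalent norm $|\cdot|_\rho$ on $Y$, and $\eta_\rho>0$ with the following property.*

*Let $w_j=w_0\rho^j$, $|x_*|_\rho\le w_0/4$ and $j_*\in\mathbb N_0\cup\{\infty\}$. Set $x_0(z)=x_*+z$ and*

$$
D_j=\{z\in Z_\rho:\ |x_i(z)|_\rho\le w_i\text{ for all }i\le j\}.
$$

*Suppose that for each $j<j_*$ the map $x_{j+1}:D_j\to Y$ is continuous and satisfies*

$$
|x_{j+1}-\mathcal Mx_j|_\rho<\eta_\rho w_j.\tag{5.2}
$$

*Then the sets $D_j$, $j\le j_*$, have a common point.*

**Proof.** By Lemma 5.2 there is an invariant splitting $Y=Y^s\oplus Y^u$ with $\dim Y^u<\infty$. Choose an equivalent norm with $|x|_\rho=\max\{|x^s|_\rho,|x^u|_\rho\}$ and

$$
|\mathcal Mx^s|_\rho\le(\rho-\eta_\rho)|x^s|_\rho,\qquad|\mathcal Mx^u|_\rho\ge(\rho+\eta_\rho)|x^u|_\rho.
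$$

Since $C_c^\infty$ is dense in $Y$, there is a linear map $\iota:Y^u\to C_c^\infty$ with $|\iota x-x|_\rho\le|x|_\rho/4$. Put $Z_\rho=\iota Y^u$. Then $z\mapsto x_0^u(z)$ is an affine isomorphism, and $|x_0^u|_\rho\le w_0$ implies $|x_0^s|_\rho\le2w_0/3$. By (5.2), $|x_{j+1}^s|_\rho<w_{j+1}$ holds automatically on $D_j$. If $Y^u=\{0\}$, this finishes the proof.

Otherwise set $O_j=\{z\in D_j:|x_j^u|_\rho<w_j\}$. On $D_j\setminus O_j$, (5.2) gives $|x_{j+1}^u|_\rho>w_{j+1}$, so $D_{j+1}\subset O_j$. By induction, $D_j$ is compact, $O_j$ is open, and $|x_j^u|_\rho=w_j$ on $\partial O_j$.

By (5.2), the linear homotopy from $x_{j+1}^u$ to $\mathcal Mx_j^u$ has no zero on $\partial O_j$. Homotopy invariance and excision for the Brouwer degree give

$$
\deg(x_{j+1}^u,O_{j+1},0)=\pm\deg(x_j^u,O_j,0).
$$

The degree for $j=0$ is $\pm1$. Hence the nested compact sets $D_j$ are all nonempty. ∎

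### 5.2 Error bound down to the wavelength scale

**Theorem 5.4 (Collapse for $d=3$).** *Let $d=3$, let Assumptions 2.1 and 2.2 hold, and fix $\gamma\in(0,1)$ and $C_p>0$. There are a finite-dimensional real space $Z\subset C_c^\infty(\mathbb R^3,V)$ and constants $\delta,\varepsilon_*,c,C>0$ such that the following holds for every $q\in Y$ with $\|q-\Theta\nu\|_{W^4}\le\delta$.*

1. *There is $p_0\in q+Z$ for which the solution $\psi^0$ of (2.2), with $F=0$ and $\psi^0(0)=p_0$, exists on $[0,1)$ and satisfies $\lambda\|\psi^0-\phi\|_W\to0$ as $\tau\to1$.*

2. *For every $\varepsilon\le\varepsilon_*$ and every $p_1$ with $\|p_1\|_W\le C_p$, there is $z\in Z$ with $\|z\|_{W^4}\le C\varepsilon^\gamma$ such that the solution of (1.1) with $p=p_0+z+\varepsilon p_1$ exists as long as $\lambda=\sqrt{1-\varepsilon t}\ge\varepsilon/\varepsilon_*$. On this whole interval,*
$$
\Big\|u(t)-\Big(\psi^0(\varepsilon t,x-c_gt)e^{i(\kappa\cdot x-\omega t)/\varepsilon}+c.c.\Big)\Big\|_W\le\frac C\lambda\Big(\frac\varepsilon\lambda\Big)^\gamma,\qquad\|u(t)\|_\infty\ge\frac c\lambda.\tag{5.3}
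$$

*In particular, the amplitude at the final time is at least $c\varepsilon_*/\varepsilon$.*

Taking $q\in C_c^\infty$ and $p_1=0$ gives smooth, compactly supported data.

**Proof.** Choose $\rho_1\in(1/2,1)$ and $\rho_2\in[2^\gamma,2)$ to which Lemma 5.3 applies. Increasing $\gamma$ only strengthens the claim, so we may assume $\rho_2=2^\gamma$. Put $Z=Z_{\rho_1}+Z_{\rho_2}$ and

$$
M=1+\max_{[0,3/4]}\big(\|\phi\|_{W^4}+\|\phi\|_X+\|\partial_\tau\phi\|_X\big),\qquad R=(C_0M^4)^4.
$$

We use the steps $\tau_j=1-4^{-j}$ and the scales $\lambda_j=2^{-j}$, and we include the phase $\lambda_j^{i\varkappa}$ in the rescaled envelopes (2.5). Every rescaled step is then $[0,3/4]$, the rescaled version of $\phi$ is $\phi$ itself, and

$$
\psi_{j+1}(0)=\mathcal S\psi_j(3/4).
$$

Below, $\delta_1$ and $\varepsilon_*$ are small numbers on which the constants $C$ do not depend.

**Step 1: The limiting envelope.** Apply Lemma 5.3 with $\rho=\rho_1$, $w_0=\delta_1$, $j_*=\infty$ and

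$$
x_j(z)=\mathcal R^j(q+z)-\phi_0.
$$

The left-hand side of (5.2) is $O(w_j^2)$. The hypotheses therefore hold if $\delta_1$ is small and $\delta$ is a small multiple of $\delta_1$. We obtain $p_0\in q+Z$ with

$$
\sup_{[0,3/4]}\|\psi_j^0-\phi\|_Y\le C\delta_1\rho_1^j\qquad\text{for all }j.\tag{5.4}
$$

This proves the first assertion.

**Step 2: The remainder.** Let $j_*$ be the largest index with $\varepsilon_{j_*}=2^{j_*}\varepsilon\le\varepsilon_*$. For $z\in Z_{\rho_2}$, solve (2.1)–(2.3) with $p=p_0+z+\varepsilon p_1$ and $\psi(0)=p_0+z$. In Lemma 5.3 take

$$
\rho=\rho_2,\qquad x_*=0,\qquad w_j=\varepsilon_j^\gamma,\qquad x_j(z)=\psi_j(0)-\psi_j^0(0).
$$

By (2.4), there is $C_r\ge C_0M^5$ with $\|r(0)\|_W\le C_r\varepsilon$ for all $z\in D_0$. We claim that for $j\le j_*$ and $z\in D_j$ the solution exists throughout the $j$-th step, with

$$
\|r_j(0)\|_W\le C_r\varepsilon_j,\qquad\|r_j\|_W\le3C_r\varepsilon_j,\qquad\|\psi_j-\psi_j^0\|_Y\le C\varepsilon_j^\gamma.\tag{5.5}
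$$

Assume the first inequality for some $j$. As long as $\|\psi_j-\phi\|_Y\le R^{-1/4}$, Proposition 3.3 applies with $\vartheta=1$, provided $\varepsilon_*$ is small. It gives the second inequality. Then (2.6) gives $\|F_j\|_Y\le C\varepsilon_j$, and Lipschitz dependence gives the third inequality. Together with (5.4), this yields

$$
\|\psi_j-\phi\|_Y\le C(\delta_1+\varepsilon_*^\gamma)<R^{-1/4}.
$$

By continuity, the solution exists and these bounds hold on the whole step. Finally,

$$
\|r_{j+1}(0)\|_W=\tfrac12\|r_j(3/4)\|_W\le\tfrac32C_r\varepsilon_j\le C_r\varepsilon_{j+1}.
$$

This proves the claim by induction.

**Step 3: Choice of the correction.** By Step 2, the map $x_{j+1}$ is defined and continuous on $D_j$. Using (5.4) and the smoothness of $\mathcal R$, we obtain

$$
\begin{aligned}
x_{j+1}&=\mathcal R(\psi_j^0(0)+x_j)-\mathcal R(\psi_j^0(0))+O(\varepsilon_j)\\
&=\mathcal Mx_j+O\big((\delta_1+\varepsilon_*^\gamma+\varepsilon_*^{1-\gamma})\,w_j\big).
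\end{aligned}
$$

Hence (5.2) holds for small $\delta_1$ and $\varepsilon_*$. Lemma 5.3 provides $z\in D_{j_*}$, and $\|z\|_Y\le C\varepsilon^\gamma$ because $z\in D_0$.

The corresponding solution exists until $\lambda=2^{-j_*-1}<\varepsilon/\varepsilon_*$. On the $j$-th step we have $\lambda\simeq\lambda_j$, so (5.5) and Lemma 3.1 give the error bound in (5.3). With (2.7) and (5.4) they also give

$$
\|v_j\|_\infty\ge\|\phi\|_\infty-C(\delta_1+\varepsilon_*^\gamma)\ge\tfrac12\|\Theta\nu\|_\infty.
$$

This is the lower bound in (5.3). ∎

### 5.3 Discussion

**Divergence constraints.** The proof of Theorem 5.4 is unchanged if $p_1$ depends continuously on $z$ and stays bounded in $W$. In both theorems one can therefore impose $\operatorname{div}\mathsf B=\operatorname{div}(\mathsf E+\mathsf P)=0$. It suffices to replace each transverse field $he^{i\kappa\cdot x/\varepsilon}$ in the data by

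$$
\varepsilon\operatorname{curl}\big(i|\kappa|^{-2}(\kappa\times h)\,e^{i\kappa\cdot x/\varepsilon}\big).
$$

This changes $h$ by $O(\varepsilon)$ in $W$.

**Higher-order nonlinearities.** One may add $\varepsilon^{-2}\mathcal N(\varepsilon u)$ to the right-hand side of (1.1), where $\mathcal N$ is real analytic near zero and vanishes to fourth order. On each rescaled step this adds only $O(\varepsilon_jM^4)$ to the term $\mathcal E$ in Proposition 3.3, so both theorems remain valid. An example is the saturated law $\varepsilon|\mathsf P|^2\mathsf P/(1+\varepsilon^2|\mathsf P|^2)$ in (1.2).

**What remains open.** For $d=3$, the data in Theorem 5.4 contain a finite-dimensional correction which depends on $\varepsilon$. We do not obtain an open set of $\varepsilon$-independent envelopes, as we do for $d=2$. With our method this would require information on the unstable spectrum of $\mathcal M$. For $d=2$, we do not know the optimal loss in (1.5). In both dimensions our results end when the pulse approaches the wavelength scale. They do not decide whether it then disperses, forms a filament, or becomes singular.
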